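# The Noisy Power Method Is Exactly Solvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The noisy power method of Hardt and Price repeatedly multiplies a subspace by a matrix $A$ and perturbs the product. Existing analyses treat the perturbation as an error to be bounded. We show that under Gaussian noise the method is a reversible Markov chain, and that its stationary law is exactly the matrix Bingham distribution, with density proportional to $\exp(\|AX\|_F^2/2\sigma^2)$. This holds for every symmetric matrix, every rank and every noise level $\sigma$. The chain mixes in $\tilde O(d+\|A\|^2/\sigma^2)$ steps from any start, and it reaches a sharp, gap-free error bound much sooner. The same symmetry appears in all three standard applications of the method.

**Private PCA.** The private power method and the exponential mechanism, so far studied as competing algorithms, coincide in the limit. The privacy loss of the last iterate stays bounded however long the method runs, and it eventually satisfies *pure* differential privacy with optimal error. Short runs achieve near-optimal error without an eigengap, which answers two questions of Hardt and Price.

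**Streaming PCA.** For Gaussian data we find the exact limiting law of the streaming power method, for every covariance and batch size.

**Alternating minimization.** With fresh Gaussian measurements, alternating least squares also has an explicit law. It recovers a rank-$p$ matrix from every start once each step uses $p(2d-p)$ measurements, the number of degrees of freedom. With two fewer measurements it fails.

## 1 Introduction

The power method is often run with inexact products. The error may come from sampling, from missing entries, or from noise added for privacy. Hardt and Price [HP14] gave one analysis for all these cases. It bounds the norm of the error and shows that each step still makes progress. The analysis needs an eigengap that dominates the error, and it does not describe what the algorithm does once progress stops.

In this paper we determine the distribution to which the algorithm converges. Figure 1 shows the basic case.

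> **Input:** Symmetric $A\in\mathbb R^{d\times d}$, dimension $1\le p<d$, noise level $\sigma>0$, number of iterations $L$
> 1. Choose $X_0\in\mathbb R^{d\times p}$ with orthonormal columns.
> 2. For $\ell=1$ to $L$:
>    - (a) $Y_\ell\leftarrow AX_{\ell-1}+G_\ell$, where $G_\ell\sim N(0,\sigma^2)^{d\times p}$.
>    - (b) Let $X_\ell$ be an orthonormal basis of the range of $Y_\ell$.
>
> **Output:** The range of $X_L$
>
> *Figure 1: The noisy power method (NPM) with Gaussian noise.*

We identify a subspace with any orthonormal basis $X$ of it and write $P_X=XX^\top$. Densities of subspaces are relative to the uniform distribution. The singular values of $A$ are $\sigma_1\ge\dots\ge\sigma_d$, and $M_+$ is the positive part of a symmetric matrix $M$. The letters $C,c$ denote positive absolute constants, and $\delta\in(0,1/2]$. Throughout, $K$ is any number with
$$K\ge d+\|A\|^2/\sigma^2 .$$

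**Theorem 1.1.** *The subspaces $X_\ell$ of NPM form a reversible Markov chain. Its stationary law $\pi_p$ has density proportional to*
$$\exp\!\big(\|AX\|_F^2/2\sigma^2\big).$$
*From every start, the law of $X_L$ is within total variation distance $\delta$ of $\pi_p$ once $L\ge CK\log(K/\delta)$.*

The law $\pi_p$ is a matrix Bingham distribution. The formula involves no approximation, even when the noise is much larger than every eigengap. The reason is that a step of NPM resamples one factor of the rank-$p$ matrix $YX^\top$ from the weight $\exp(-\|YX^\top-A\|_F^2/2\sigma^2)$, and this weight is invariant under transposition.

Full mixing can be slow. For $A=aI$ in the plane, the chain is a random walk on a circle with steps of size about $\sigma/a$. Accuracy comes much sooner. We show that after a few steps the iterate is trapped between two exact Bingham samples, one of lower and one of higher dimension. This gives the following bound.

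**Theorem 1.2.** *Let $\eta\in(0,1]$, $L\ge C\eta^{-1}\log(K/\delta)$ and $D=d+\log(K/\eta\delta)$. From every start, with probability $1-\delta$ the projector $P=P_{X_L}$ satisfies*
$$\big\|(I-P)\big(A^2-(1+\eta)\sigma_{p+1}^2I\big)_+(I-P)\big\|\le CD\sigma^2,$$
$$\big\|P\big((1-\eta)\sigma_p^2I-A^2\big)_+P\big\|\le CD\sigma^2 .$$
*If $\sigma_p^2\ge(1+\eta)\sigma_{p+1}^2+CD\sigma^2$, then the law of $X_L$ is also within total variation distance $\delta$ of $\pi_p$.*

Note that $D=O(d)$ unless $K/\eta\delta$ is exponentially large. The first inequality has two immediate consequences.

**Corollary 1.3.** *In Theorem 1.2 we have $\|(I-P)A\|^2\le(1+\eta)\sigma_{p+1}^2+CD\sigma^2$. If $U$ holds the top $k\le p$ singular vectors and $\eta=(\sigma_k^2-\sigma_{p+1}^2)/2\sigma_k^2>0$, then*
$$\|(I-P)U\|\le \frac{C\sigma\sqrt D}{\sqrt{\sigma_k^2-\sigma_{p+1}^2}} .$$

The corresponding bound in [HP14] is $\sigma\sqrt d/(\sigma_k-\sigma_{k+1})$, and it needs oversampling. Ours has the square root of the gap, needs no oversampling, and is tight up to a constant (Section 2.2). The corollary also gives the Gaussian-noise case of both conjectures in [HP14], with $\log K$ as the logarithm in the iteration count. We make no claim about adversarial noise.

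### 1.1 Application to privacy-preserving spectral analysis

An algorithm is $(\varepsilon,\delta)$-differentially private if $\Pr\{M(A)\in S\}\le e^\varepsilon\Pr\{M(A')\in S\}+\delta$ for all neighboring $A,A'$ and all $S$. The case $\delta=0$ is called pure. We assume $\varepsilon\le1$, work in exact arithmetic, and take $X_0$ independent of the input. We treat two notions of neighbors.

- Under *row changes*, $A-A'$ has nuclear norm at most 1. This covers adding a term $zz^\top$ with $\|z\|\le1$. Put $r=1$.
- Under *spectral changes*, $\|A-A'\|\le1$. Put $r=p$.

There are two standard iterative approaches to private PCA. One is Figure 1, analyzed by composition, so that the privacy loss grows with $L$ [HR13, HP14]. The other is the exponential mechanism, which samples a Bingham distribution. Chaudhuri, Sarwate and Sinha [CSS13] implement it by a Markov chain with no convergence guarantee. By Theorem 1.1, *the first algorithm converges to the second*. In particular, NPM on $A^{1/2}$ with $\sigma^2=1/\varepsilon$ samples the distribution of [CSS13].

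**Theorem 1.4.** *Consider inputs with $\|A\|\le\Lambda$, and let $K=d+\Lambda^2/\sigma^2$.*

1. *For every $L$, NPM is $(\varepsilon,\delta)$-differentially private if $\sigma^2\ge Cr\varepsilon^{-2}\log(1/\delta)\cdot\min\{L,\,K\log(K/\delta)\}$.*
2. *For every $L\ge CK(pK+\log(1/\varepsilon))$, NPM is $(\varepsilon,0)$-differentially private if $\sigma^2\ge4r\Lambda/\varepsilon$.*

For positive semidefinite $A$, define the *lost variance* of a $k$-dimensional subspace as $\sum_{i\le k}\sigma_i-\operatorname{tr}(X^\top AX)$. This is the objective of Dwork, Talwar, Thakurta and Zhang [DTTZ14].

**Corollary 1.5.** *For inputs $0\preceq A\preceq\Lambda I$, run NPM on $A+\Lambda I$ with $p=k$ and $\sigma^2=8\Lambda/\varepsilon$. After any number $L\ge Ck(d+\varepsilon\Lambda)^2\log(2/\varepsilon)$ of steps, the output is $(\varepsilon,0)$-differentially private under row changes. Its expected lost variance is at most $18kd/\varepsilon$.*

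This order is optimal for $k\le d/2$ and $\Lambda\ge d/\varepsilon$, by the usual packing argument applied to multiples of projectors. Far fewer steps suffice if we allow a larger error. Each step costs $O(k\cdot\mathrm{nnz}(A)+dk^2)$.

**Theorem 1.6.** *Let $0\preceq A\preceq \Lambda I$, $p=k$, $h=\log(d+\Lambda^2)$ and $\alpha=\varepsilon^{-1}\sqrt{r(d+h)h\log(1/\delta)}$. Suppose we are given $\hat\lambda$ with $\sigma_{k+1}\le\hat\lambda\le2(\sigma_{k+1}+\alpha)$. Then NPM with $L=O((1+\hat\lambda/\alpha)h)$ and suitable $\sigma$ is $(\varepsilon,\delta)$-differentially private. With probability $9/10$,*
$$\|(I-P_{X_L})A\|\le\sigma_{k+1}+C\alpha\qquad\text{and the lost variance is at most } Ck\alpha .$$
*After a randomized rounding of the output, the same holds with $(\varepsilon,0)$-differential privacy and $\alpha=\tilde O(d\sqrt{rk}/\varepsilon)$.*

The estimate $\hat\lambda$ is treated as public, and only the utility depends on its accuracy. The Laplace mechanism can supply it. For the variance bound alone, one can instead run on $A+\Lambda I$ with $\hat\lambda=2\Lambda$.

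Under row changes the lost variance is $\tilde O(k\sqrt d/\varepsilon)$, which matches the near-optimal bound of [DTTZ14]. Hardt and Price asked for an analysis of the power method under this objective. Under spectral changes and pure privacy the error is $\tilde O(kd/\varepsilon)$, which matches the packing bound of Kapralov and Talwar [KT13]. This removes the factor $\sqrt k$ left open in [HP14], along with the dependence on the eigengap.

### 1.2 Application to memory-efficient streaming PCA

The streaming power method (SPM) of Mitliagkas, Caramanis and Jain [MCJ13] replaces step (a) by $Y_\ell=\sum_{i=1}^b z_iz_i^\top X_{\ell-1}$, using a fresh batch of $b$ samples. The noise now depends on the iterate, but the chain is still reversible.

**Theorem 1.7.** *Let the samples be drawn from $N(0,\Sigma)$ with $\Sigma\succ0$, and let $b\ge p$. Then SPM is reversible. From every start it converges in total variation to the law with density proportional to*
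$$\det(X^\top\Sigma X)^{(b-p)/2}\,\det(X^\top\Sigma^{-1}X)^{-(b+d-p)/2}.$$
*If $\eta\le1/2$ and $b\ge C(d/\eta)\log(d/\eta)$, then with probability $1-e^{-pd}$ under this law, $\det(X^\top\Sigma X)^{1/p}$ is at least $1-\eta$ times its maximum.*

So batches of size about $d/\eta$ give accuracy $\eta$, with no eigengap. Estimating $\Sigma$ to that accuracy from one batch takes about $d/\eta^2$ samples.

### 1.3 Application to alternating minimization

In matrix sensing we observe $y_i=\langle\Gamma_i,A\rangle+\tau\xi_i$, where the matrices $\Gamma_i$ and scalars $\xi_i$ are independent standard Gaussians. Alternating least squares (ALS) replaces step (a) by
$$Y_\ell=\arg\min_Y\sum_{i=1}^m\big(y_i-\langle\Gamma_i,YX_{\ell-1}^\top\rangle\big)^2,$$
using $m\ge dp$ fresh measurements. Since $A$ is symmetric, the updates of the left and right factors both have this form. Jain, Netrapalli and Sanghavi [JNS13] first analyzed ALS as a noisy power method.

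**Theorem 1.8.** *Let $s(X)=\tau^2+\|A(I-P_X)\|_F^2$. On $\{s>0\}$, ALS is reversible with respect to the density $s(X)^{-(m-dp+1)/2}$. Suppose further that $\tau=0$ and that $A$ has rank $p$ and range $U$.*

1. *If $m\ge p(2d-p)$, then $X_L\to U$ almost surely from every start.*
2. *If $m\le p(2d-p)-2$, then $X_L\to U$ has probability zero from every start other than $U$.*

The threshold does not depend on the condition number. Theorems 1.7 and 1.8 describe limits, and we do not prove quantitative convergence rates for these two chains.

### 1.4 Related Work

**Noisy power iteration.** Balcan, Du, Wang and Yu [BDWY16] improve the gap dependence of [HP14] by oversampling. Allen-Zhu and Li [AL17] give gap-free bounds for Oja's algorithm under rank-one updates. Gu, Kumar, Tian and Yang [GKTY26] and Ene and Nguyen [EN26] give gap-free analyses for a single vector, with applications to privacy. Düngler and Sanyal [DS26] study private block updates. For sample-split ALS in rank one, Chandrasekher, Lou and Pananjady [CLP22] give sharp predictions under a different measurement model. It is folklore that the continuous-time power method is a gradient flow, so that adding Brownian noise yields a Gibbs law. Theorem 1.1 says that the discrete algorithm has no discretization error at all.

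**Privacy.** Polynomial-time Bingham samplers are known for $p=1$ [KT13, GLLR21] and for complex subspaces [LMV21]. Altschuler and Talwar [AT22] show that the privacy loss of noisy gradient descent stops growing for convex losses. Theorem 1.4 is an analogue for a nonconvex problem. The rounding in Theorem 1.6 is a standard way to obtain pure privacy; see [LWMW25].

**Random matrix products.** The laws in Theorems 1.1 and 1.7 are invariant measures of products of i.i.d. matrices. Such measures are rarely explicit. Known solvable cases mostly concern rotation-invariant factors [New86, For13] or $2\times2$ matrices [MTW08]. Bednarski, DeWitt and Quas [BDQ25] show that additive noise separates the singular values of a product. Section 3.3 uses their reduction to pairs of nested subspaces. We combine it with a quantitative form of Furstenberg's $L^2$ argument [Fur63] to control the dependence on $d$.

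### 1.5 Open Questions

Does the bound in part 2 of Theorem 1.4 hold for *every* $L$, up to logarithmic factors, when $X_0$ is uniform? Our proof waits for the chain to mix. It would also be useful to have versions of Theorem 1.2 for SPM and ALS, and to know whether some method with momentum is exactly solvable.

## 2 The stationary law

In Sections 2 and 3 we rescale so that $\sigma=1$. Standard facts (F1)–(F5) are stated in the appendix.

### 2.1 Detailed balance

**Lemma 2.1.** *Let $F\ge0$ be a function on $d\times d$ matrices with $F(Z)=F(Z^\top)$. Suppose that, given $X$, the matrix $Y\in\mathbb R^{d\times p}$ has density $F(YX^\top)/w(X)$. Then the chain $X\mapsto\operatorname{range}(Y)$ is reversible with respect to the density $w$.*

*Proof.* Write $Y=X'R$, with $X'$ orthonormal and $R\in\mathbb R^{p\times p}$. By (F1), the transition density $k(X,X')$ satisfies
$$w(X)\,k(X,X')=c_{d,p}\int F(X'RX^\top)\,|\det R|^{d-p}\,dR .$$
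Substituting $R\to R^\top$ and using $F(Z)=F(Z^\top)$ exchanges $X$ and $X'$. ∎

For orthonormal $X$ we have
$$\|YX^\top-A\|_F^2=\|Y-AX\|_F^2+\|A\|_F^2-\|AX\|_F^2. \tag{1}$$
So the lemma applies to NPM with $F(Z)=\exp(-\|Z-A\|_F^2/2)$ and $w(X)\propto\exp(\|AX\|_F^2/2)$. This proves the first part of Theorem 1.1.

We also record the transition density:
$$k(X,X')=e^{-\|AX\|_F^2/2}\;\mathbb E\,e^{\langle R,\,X'^\top AX\rangle}. \tag{2}$$
Here $R$ has density proportional to $|\det R|^{d-p}e^{-\|R\|_F^2/2}$, so $\|R\|_F^2\sim\chi^2_{dp}$. The normalization follows from the case $A=0$.

### 2.2 Concentration

Let $B$ be symmetric with eigenvalues $b_1\ge\dots\ge b_d$, and work in its eigenbasis. Let $X$ have density proportional to $\exp\operatorname{tr}(BP)$, where $P=P_X$. The law $\pi_p$ is the case $B=A^2/2$.

Almost every subspace has a unique orthonormal basis whose top $p\times p$ block is positive definite. Let $S$ be the bottom block of this basis, with rows indexed by $j>p$. The diagonal blocks of $P$ are $I-S^\top S$ and $SS^\top$. Hence
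$$\sum_{i\le p}b_i-\operatorname{tr}(BP)=\sum_{i\le p<j}(b_i-b_j)S_{ji}^2. \tag{3}$$
Under the uniform law, $S$ has density proportional to $\det(I-SS^\top)^{-1/2}$ on $\{\|S\|<1\}$, by (F2).

**Lemma 2.2.** *For each $i\le p$ we have $\mathbb E\sum_{j>p}(b_i-b_j)S_{ji}^2\le2d$. In particular, $(b_i-b_{p+1})\,\mathbb E(1-P_{ii})\le2d$.*

*Proof.* Condition on the other columns of $S$ and on the direction of column $i$, which we call $s$. Write $I-SS^\top=H-ss^\top$, and write $s=v\sin\theta$ with $v^\top H^{-1}v=1$. Then $\det(I-SS^\top)=\det H\cdot\cos^2\theta$.

With $n=d-p$, the conditional density of $\theta\in[0,\pi/2]$ is therefore proportional to $\sin^{n-1}\theta\,e^{-a\sin^2\theta}$. Here $a\sin^2\theta\ge0$ is the quantity to be bounded. Let $M(a)$ be the normalizing integral, and substitute $\theta=2\phi$ in $M(a/2)$. For $\phi\le\pi/4$ we have $2\sin^2\phi\le\sin^2 2\phi\le4\sin^2\phi$, so $M(a/2)\le2^nM(a)$.

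Thus $\mathbb E\,e^{a\sin^2\theta/2}\le2^n$, and Jensen's inequality gives the first claim. The second follows from $1-P_{ii}=\sum_jS_{ji}^2$. ∎

Call a $j$-dimensional subspace with projector $P$ *$E$-good* if
$$\|(I-P)(A^2-\sigma_{j+1}^2I)_+(I-P)\|\le E\quad\text{and}\quad\|P(\sigma_j^2I-A^2)_+P\|\le E .$$
Unit vectors in such a subspace satisfy $\|Ax\|^2\ge\sigma_j^2-E$. Unit vectors orthogonal to it satisfy $\|Ax\|^2\le\sigma_{j+1}^2+E$.

**Lemma 2.3.** *A sample from $\pi_p$ is $60(d+u)$-good with probability at least $1-2e^{-u}$.*

*Proof.* Let $H=(B-b_{p+1}I)_+$. Fix a unit vector $w$, and put $y=H^{1/2}w$ and $f=y^\top(I-P)y$.

Tilting the law by $e^{tf}$ replaces $B$ by $B_t=B-tyy^\top$. Let $t\le1/2$ and $H_t=H-tyy^\top$. Since $yy^\top\preceq H$, we have $H_t\succeq H/2$. So the first $p$ coordinates still span a top eigenspace of $B_t$, and the next eigenvalue is still $b_{p+1}$.

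By sign symmetry, $\mathbb E_t(I-P)$ is diagonal in the eigenbasis of $B_t$. Lemma 2.2, applied to $B_t$, gives
$$\frac{d}{dt}\log\mathbb E\,e^{tf}=\mathbb E_tf\le2d\cdot y^\top H_t^\dagger y\le4d .$$
Hence $\mathbb E\,e^{f/2}\le e^{2d}$. A union bound over a $1/2$-net of $5^d$ vectors $w$ shows that $\|(I-P)H^{1/2}\|^2\le30(d+u)$ with probability $1-e^{-u}$. For $B=A^2/2$ this is the first condition. For the second, apply the same bound to $X^\perp$, whose law has parameter $-B$. ∎

**Tightness.** Differentiate $\int P_{ij}e^{\operatorname{tr}BP}$ along rotations of the $(i,j)$ plane. This gives $\mathbb E(P_{ii}-P_{jj})=2(b_i-b_j)\,\mathbb EP_{ij}^2$.

Now suppose that $p\le d/2$, $\sigma_1=\sigma_p$ and $\sigma_{p+1}=\sigma_d$. Put $x=\mathbb E(1-P_{11})$. Then $\mathbb EP_{jj}\le x$ for $j>p$, and $\sum_{j>p}P_{1j}^2\le1-P_{11}$. Summing the identity over $j>p$ gives $(d-p)(1-2x)\le(\sigma_p^2-\sigma_{p+1}^2)x$. Hence $x\ge\frac14\min\{1,\,d/(\sigma_p^2-\sigma_{p+1}^2)\}$, which matches Corollary 1.3.

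## 3 Convergence of the noisy power method

Let $M_t=A+W_t$, where the $W_t$ are independent $d\times d$ standard Gaussian matrices. Put $N=M_L\cdots M_1$. Multiplying a subspace by $M_t$ performs one step of NPM, for subspaces of all dimensions at once. So after $L+1$ steps the iterate is distributed as $\operatorname{range}(NY)$, where $Y=AX_0+G$ is independent of $N$. We write $s_j(\cdot)$ for the $j$-th singular value.

### 3.1 Arbitrary initialization

One step of noise makes any start generic.

**Lemma 3.1.** *Fix an invertible $N$. Let $Y=Y_0+G\in\mathbb R^{d\times j}$, where $\|Y_0\|^2\le K$ and $G$ is standard Gaussian. Put $\kappa=30K/\delta^2$, and let $P$ project onto $\operatorname{range}(NY)$. With probability $1-\delta$,*
$$\|(I-P)N\|\le2\kappa\,s_{j+1}(N)\qquad\text{and}\qquad\|Nx\|\ge s_j(N)\|x\|/\kappa\ \text{ for all }x\in\operatorname{range}(Y).$$

*Proof.* Let $U$ hold the top $j$ right singular vectors of $N$. By (F3), (F4) and Markov's inequality, $\|Y\|\,\|(U^\top Y)^{-1}\|\le\kappa$ with probability $1-\delta$.

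For a unit vector $v$, let $x=Y(U^\top Y)^{-1}U^\top v$. Then $v-x$ is orthogonal to $U$ and has norm at most $2\kappa$. So $\|Nv-Nx\|\le2\kappa s_{j+1}(N)$, which is the first claim. For $x=Yw$ we have $\|Nx\|\ge s_j(N)\|U^\top Yw\|\ge s_j(N)\|x\|/\kappa$. ∎

One more step turns closeness of subspaces into closeness of laws.

**Lemma 3.2.** *If $X$ and $V$ have dimension $p$ and $\|(I-P_X)P_V\|\le\zeta$, then the laws of their successors are within total variation distance $K\zeta$.*

*Proof.* Principal vectors give bases with $\|X-V\|_F\le\sqrt{2p}\,\zeta$. The Gaussians centered at $AX$ and $AV$ are within distance $\|A(X-V)\|_F/2\le K\zeta$. ∎

### 3.2 Proof of Theorem 1.2

For $1\le j<d$, draw $V_j^0\sim\pi_j$ independently of the $M_t$, and let $V_j^t$ span $M_tV_j^{t-1}$. By stationarity, *every* $V_j^t$ has law $\pi_j$. This lets us control the product $N$ at all times without a gap. Put $E=60(d+\log(12L/\delta))$.

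**Lemma 3.3.** *Fix $j$. With probability $1-\delta$, the subspace $V_j^L$ is $E$-good and the following hold.*

1. $\|(I-P_{V_j^L})N\|^2\le\beta_j^2:=(4d/\delta)(\sigma_{j+1}^2+2E)^L$.
2. *If $\sigma_j^2\ge20E$, then $s_j(NV_j^0)^2\ge\alpha_j^2:=(\delta/4d)(\sigma_j^2-9E)^L$.*

*In particular, $s_{j+1}(N)\le\beta_j$, and in the second case $s_j(N)\ge\alpha_j$.*

*Proof.* We drop the subscript $j$. Let $\mathcal E$ be the event that every $V^t$ is $E$-good and that every $\|W_tV^{t-1}\|^2\le E$. By Lemma 2.3 and (F3), $\Pr(\mathcal E)\ge1-\delta/2$.

Let $Q_t=(I-P_{V^t})M_t\cdots M_1$. Since $M_t$ maps $V^{t-1}$ to $V^t$, we have $Q_t=(I-P_{V^t})M_tQ_{t-1}$. The columns of $Q_{t-1}$ are orthogonal to $V^{t-1}$. If $V^{t-1}$ is good, then conditionally on the past,
$$\mathbb E\|Q_t\|_F^2\le\|AQ_{t-1}\|_F^2+d\|Q_{t-1}\|_F^2\le(\sigma_{j+1}^2+2E)\|Q_{t-1}\|_F^2 .$$
Hence $\mathbb E[\|Q_L\|_F^2\mathbf 1_{\mathcal E}]\le d(\sigma_{j+1}^2+2E)^L$.

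For the second bound, write $M_tV^{t-1}=V^tR_t$, so that $NV^0=V^LR_L\cdots R_1$. Condition on the past and suppose $V^{t-1}$ is good. Put $Y_0=AV^{t-1}$, $G=W_tV^{t-1}$ and $H=Y_0^\top Y_0$. Then $H\succeq mI$ for $m=\sigma_j^2-E\ge19E$, and
$$R_t^\top R_t\succeq H^{1/2}(I+F)H^{1/2},\qquad F=H^{-1/2}(Y_0^\top G+G^\top Y_0)H^{-1/2}.$$
On the event $\|G\|^2\le E$ we have $\|F\|^2\le4E/m<1/4$, so $(I+F)^{-1}\preceq I-F+2F^2$. This event is symmetric under $G\to-G$, so the linear term averages to zero. Therefore
$$\mathbb E\big[(R_t^\top R_t)^{-1}\mathbf 1_{\|G\|^2\le E}\big]\preceq\frac{1+8E/m}{m}\,I\preceq\frac{I}{\sigma_j^2-9E}.$$
For $J_t=(R_t\cdots R_1)^{-1}$ we have $\|J_t\|_F^2=\operatorname{tr}\big(J_{t-1}(R_t^\top R_t)^{-1}J_{t-1}^\top\big)$. Iterating gives $\mathbb E[\|J_L\|_F^2\mathbf 1_{\mathcal E}]\le d(\sigma_j^2-9E)^{-L}$. Two applications of Markov's inequality finish the proof. ∎

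*Proof of Theorem 1.2.* The start is arbitrary, so it suffices to treat the last $\Theta(\eta^{-1}\log(K/\delta))$ steps. Take $L$ of this order. Then $E=O(D)$.

Say that $i$ *dominates* $j$ if $\sigma_i^2\ge(1+\eta)\sigma_j^2+20E$. In that case
$$\beta_{j-1}/\alpha_i\le(4d/\delta)(1+\eta)^{-L/2}. \tag{4}$$
Let $i\le p$ be the largest index that dominates $p+1$, or $0$ if there is none. Let $j\ge p$ be the smallest index such that $p$ dominates $j+1$, or $d$ if there is none. Put $V_-=V_i^L$ and $V_+=V_j^L$, with the conventions $V_0^L=\{0\}$ and $V_d^L=\mathbb R^d$.

Let $P$ project onto $\operatorname{range}(NY)$. With probability $1-4\delta$, Lemma 3.1 holds for $Y$ and Lemma 3.3 holds for $i$, $p$ and $j$. A unit vector of $V_-$ equals $Nv$ with $\|v\|\le1/\alpha_i$. A unit vector of $\operatorname{range}(NY)$ equals $Nx$ with $\|x\|\le\kappa/\alpha_p$ when $j<d$. Hence
$$\|(I-P)P_{V_-}\|\le2\kappa\beta_p/\alpha_i,\qquad\|(I-P_{V_+})P\|\le\kappa\beta_j/\alpha_p .$$
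The left-hand sides vanish when $i=0$ or $j=d$, respectively. By (4) and the choice of $L$, both are at most $\delta/K$. So, up to this error, the iterate contains $V_-$ and is contained in $V_+$.

Let $T=(A^2-(1+\eta)\sigma_{p+1}^2I)_+$. Since $i+1$ does not dominate $p+1$, we have $T\preceq(A^2-\sigma_{i+1}^2I)_++20E\cdot I$. As $V_-$ is good and $\|T\|\le K$,
$$\|(I-P)T^{1/2}\|\le\|(I-P_{V_-})T^{1/2}\|+1\le\sqrt{21E}+1 .$$
Similarly, let $T'=((1-\eta)\sigma_p^2I-A^2)_+$. Since $p$ does not dominate $j$, we have $T'\preceq(\sigma_j^2I-A^2)_++20E\cdot I$. So $\|PT'^{1/2}\|\le\|P_{V_+}T'^{1/2}\|+1\le\sqrt{21E}+1$.

Finally, if $p$ dominates $p+1$, then $V_-\sim\pi_p$. By Lemma 3.2, the next iterate is within distance $5\delta$ of $\pi_p$. Rescaling $\delta$ completes the proof. ∎

### 3.3 Mixing without a gap

When $A$ has no gap, the noise creates one in the product $N$. We first prove this for $2\times2$ matrices.

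For invertible $R\in\mathbb R^{2\times2}$, define an operator on even square-integrable functions on the unit circle, with the uniform probability measure, by
$$(T_Rf)(x)=\frac{|\det R|^{1/2}}{\|Rx\|}\,f\!\left(\frac{Rx}{\|Rx\|}\right).$$
By change of variables $T_R$ is unitary, and $T_RT_{R'}=T_{R'R}$.

**Lemma 3.4.** *Let $R$ have density proportional to $|\det R|^ne^{-\|R-B\|_F^2/2}$, where $0\le n\le K$ and $\|B\|^2\le K$. Then $\|\mathbb E\,T_R\|\le1-c/K$.*

*Proof.* The integral $\int|\det R|^ne^{-\|tR-B\|_F^2/2}dR$ is proportional to $t^{-4-2n}$. Differentiating at $t=1$ gives $\mathbb E\langle R,R-B\rangle=4+2n$. Hence $\mathbb E\|R\|_F^2\le10K$.

Let $h=e^{tH}$ with $\operatorname{tr}H=0$ and $\|H\|\le1$. Since $\det h=1$, the relative entropy of $R$ with respect to $Rh^{-1}$ is
$$\varphi(t)=\tfrac12\,\mathbb E\big(\|Rh-B\|_F^2-\|R-B\|_F^2\big).$$
We have $\varphi\ge0$, $\varphi(0)=0$, and $|\varphi''|\le CK$ on $[-1,1]$. So $\varphi(t)\le CKt^2$ there. By Pinsker's inequality, $R$ and $Rh$ are within total variation distance $1/2$ whenever $|t|\le c/\sqrt K$.

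Suppose that unit vectors $f,g$ satisfy $\langle g,\mathbb E\,T_Rf\rangle\ge1-\gamma$ with $\gamma>0$. Then $\mathbb E\|T_Rf-g\|^2\le2\gamma$. So $\|T_Rf-g\|\le4\sqrt\gamma$ with probability at least $7/8$. For $|t|\le c/\sqrt K$, this inequality therefore holds for both $R$ and $Rh$ with positive probability. Since $T_{Rh}=T_hT_R$, it follows that $\|T_hg-g\|\le8\sqrt\gamma$. Telescoping gives
$$\|T_{e^{tH}}g-g\|\le\xi:=C\sqrt{K\gamma}\qquad\text{for all }|t|\le3 .$$

Let $\mu$ be the probability measure on lines with density $g^2$. Each such map $e^{tH}$ changes the mass of any set by at most $2\xi$. Let $I$ be the set of lines within angle $\pi/8$ of the first axis, and define $I'$ likewise for the second axis. Rotations by multiples of $\pi/4$ show that $\mu(I)\le\frac14+2\xi$ and $\mu(I')\le\frac14+4\xi$. The matrix $\operatorname{diag}(3,1/3)$ maps the complement of $I'$ into $I$. Thus $\frac34-4\xi\le\frac14+4\xi$. So $\xi\ge1/16$, and $\gamma\ge c/K$. ∎

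**Lemma 3.5.** *With probability $1-3\delta$, we have $s_{p+1}(N)/s_p(N)\le2\kappa^2\delta^{-2}e^{-cL/K}$.*

*Proof.* Let $q_1,\dots,q_{p+1}$ be obtained by Gram–Schmidt from independent Gaussian vectors. Let $F_j$ be the span of the first $j$ of them, and let $r_j$ be the distance from $Nq_j$ to $NF_{j-1}$. Apply Lemma 3.1 with $Y_0=0$ to $F_{p-1}$ and $F_{p+1}$. With probability $1-2\delta$,
$$r_p\le2\kappa s_p(N)\qquad\text{and}\qquad r_{p+1}\ge s_{p+1}(N)/\kappa .$$
(For $p=1$ the first bound is trivial.) By Markov's inequality, it remains to show that $\mathbb E\sqrt{r_{p+1}/r_p}\le(1-c/K)^L$.

Let $U_t\subset U_t^+$ be the images of $F_{p-1}\subset F_{p+1}$ under $M_t\cdots M_1$. Let $Z_t\in\mathbb R^{d\times2}$ be an orthonormal basis of $U_t^+\cap U_t^\perp$, chosen as a function of this pair. Put $R_t=Z_t^\top M_tZ_{t-1}$. Then $R:=Z_L^\top NZ_0=R_L\cdots R_1$.

We have $q_p=Z_0x$, where $x$ is uniform on the circle and independent of the pairs and of the $M_t$. Moreover $r_p=\|Rx\|$ and $r_pr_{p+1}=|\det R|$. So the average of $\sqrt{r_{p+1}/r_p}$ over $x$ equals
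$$\langle1,T_R1\rangle=\langle1,T_{R_1}\cdots T_{R_L}1\rangle .$$

The matrix $W_tZ_{t-1}$ is independent of the restriction of $W_t$ to $U_{t-1}$. So, given the past and $U_t$, the matrix $Z_tR_t=(I-P_{U_t})M_tZ_{t-1}$ is a shifted standard Gaussian with two columns in $U_t^\perp$. This space has dimension $d-p+1$. By (F1), conditionally also on $U_t^+$, the matrix $R_t$ has density proportional to
$$|\det R_t|^{d-p-1}\exp\!\big(-\|R_t-Z_t^\top AZ_{t-1}\|_F^2/2\big).$$
The joint law of $(U_t,U_t^+,R_t)$ depends on the past only through the previous pair. Hence, given all the pairs, the $R_t$ are independent with these densities. The conditional expectation of the product of operators factors, and Lemma 3.4 bounds each factor. ∎

*Proof of Theorem 1.1.* It remains to prove the mixing bound. Let $Y'=AV+G'$ with $V\sim\pi_p$, so that $\operatorname{range}(NY')\sim\pi_p$. Let $P$ and $P'$ project onto the ranges of $NY$ and $NY'$. Apply Lemma 3.1 to both $Y$ and $Y'$, and then apply Lemma 3.5. With probability $1-5\delta$,
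$$\|(I-P)P'\|\le2\kappa^2\,\frac{s_{p+1}(N)}{s_p(N)}\le\frac\delta K$$
once $L\ge CK\log(K/\delta)$. Now apply Lemma 3.2 and rescale $\delta$. ∎

Pure privacy needs pointwise convergence of the density.

**Corollary 3.6.** *Let $\gamma\le1/2$ and $L\ge CK(pK+\log(1/\gamma))$. Then the density of $X_L$ is everywhere within a factor $1\pm\gamma$ of the density of $\pi_p$.*

*Proof.* In (2), use $\langle R,B\rangle\le\|R\|_F^2/4+\|B\|_F^2$. This gives $k(X,X')\le2^{dp/2}e^{p\|A\|^2}$. The density of $\pi_p$ is at least $e^{-p\|A\|^2/2}$. So $k(X,X')/\pi_p(X')$ lies in $[0,e^{2pK}]$, and its mean over $X\sim\pi_p$ is 1. Apply Theorem 1.1 to $X_{L-1}$ with $\delta=\gamma e^{-2pK}$. ∎

## 4 Privacy-preserving singular vector computation

For neighbors $A,A'$ and orthonormal $X$, both $\|(A-A')X\|_F^2$ and the nuclear norm of $(A-A')X$ are at most $r$.

*Proof of Theorem 1.4.* Fact (F5) covers the term $L$ in the minimum. Let $T=O(K\log(K/\delta))$ be the time needed to mix to distance $\delta/16$. By (F5), $X_T$ is $(\varepsilon,\delta/2)$-private. For $L>T$ and every input, the laws of $X_L$ and $X_T$ are within distance $\delta/8$. So $X_L$ is private with parameters $\varepsilon$ and $\delta/2+(1+e)\delta/8\le\delta$.

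For the second part,
$$\big|\,\|AX\|_F^2-\|A'X\|_F^2\big|=\big|\langle(A-A')X,(A+A')X\rangle\big|\le2r\Lambda .$$
So the two stationary densities are within a factor $e^{2r\Lambda/\sigma^2}\le e^{\varepsilon/2}$ of each other. Apply Corollary 3.6 with $\gamma=\varepsilon/8$. ∎

*Proof of Corollary 1.5.* The shifted matrix has norm at most $2\Lambda$, so we may take $K=d+\varepsilon\Lambda/2$. Privacy follows from Theorem 1.4.

Here $b_i=(\sigma_i+\Lambda)^2/2\sigma^2$. For $i\le k<j$ this gives $\sigma_i-\sigma_j\le(\sigma^2/\Lambda)(b_i-b_j)$. By identity (3) applied to $A$, the lost variance is $\sum(\sigma_i-\sigma_j)S_{ji}^2$. By Lemma 2.2, its stationary mean is at most $2kd\sigma^2/\Lambda=16kd/\varepsilon$. Corollary 3.6 costs a further factor of $9/8$. ∎

*Proof of Theorem 1.6.* Put $\lambda=\sigma_{k+1}$, $\eta=\alpha/(\hat\lambda+\alpha)$, $L=\lceil Ch/\eta\rceil$ and $\sigma^2=8rL\varepsilon^{-2}\log(1/\delta)$. By (F5), the whole sequence of iterates is private.

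Since $\sigma\ge1$, we may apply Theorem 1.2 with $K=d+\Lambda^2$ and failure probability $1/100$. As $\alpha\ge1$, we have $1/\eta\le2\Lambda+3$ and $D=O(d+h)$. Therefore
$$\eta\lambda\le\alpha,\qquad D\sigma^2=O(\alpha^2/\eta)=O(\alpha(\lambda+\alpha)).$$
Corollary 1.3 gives $\|(I-P)A\|\le\lambda+O(\alpha)$.

For $x\ge0$, the bound $\eta\lambda\le\alpha$ implies
$$(x-\lambda)_+\le\alpha+\frac{(x^2-(1+\eta)\lambda^2)_+}{\lambda+\alpha},\qquad(\lambda-x)_+\le2\alpha+\frac{3\,((1-\eta)\lambda^2-x^2)_+}{\lambda+\alpha}.$$
By Theorem 1.2, both $(I-P)(A-\lambda I)_+(I-P)$ and $P(\lambda I-A)_+P$ therefore have norm $O(\alpha)$. Each has rank at most $k$, and the sum of their traces equals the lost variance. So the lost variance is $O(k\alpha)$.

For pure privacy, round the entries of $X_L$ to a grid of width $K^{-3}$. This changes both error measures by $O(1)$. The rounded matrix lies in a fixed set $\Omega$ with $\log|\Omega|=O(kdh)$. Run the algorithm with $\delta=\varepsilon/(100|\Omega|)$. With probability $1/100$, replace its output by a uniform element of $\Omega$.

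Every output now has probability at least $1/(100|\Omega|)$, and $\delta\le(e^\varepsilon-1)/(100|\Omega|)$. So the additive term $\delta$ is absorbed into the factor $e^\varepsilon$. Since $\log(1/\delta)=\tilde O(kd)$, we get $\alpha=\tilde O(d\sqrt{rk}/\varepsilon)$. ∎

## 5 Memory-efficient streaming PCA

**Lemma 5.1.** *Let $\Gamma\in\mathbb R^{d\times b}$ be standard Gaussian with $b\ge p$, and let $V\in\mathbb R^{d\times p}$ be orthonormal. Then $Z=\operatorname{range}(\Gamma\Gamma^\top V)$ has density proportional to $|\det(Z^\top V)|^{b-p}$.*

*Proof.* Take $V$ to be the first $p$ coordinates, and split $\Gamma$ into row blocks $\Gamma_1,\Gamma_2$. Then $Z$ is the range of $\binom IT$, where $T=\Gamma_2\Gamma_1^\top S^{-1}$ and $S=\Gamma_1\Gamma_1^\top$.

Given $\Gamma_1$, the rows of $T$ are independent $N(0,S^{-1})$ vectors. Integrating against the Wishart density of $S$ shows that $T$ has density proportional to
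$$\int_{S\succ0}\det(S)^{\frac{d-p}2+\frac{b-p-1}2}e^{-\operatorname{tr}(S(I+T^\top T))/2}\,dS\;\propto\;\det(I+T^\top T)^{-(b+d-p)/2}.$$
For $b=p$ the subspace is uniform. Dividing by this case leaves $\det(I+T^\top T)^{-(b-p)/2}=|\det(Z^\top V)|^{b-p}$. ∎

*Proof of Theorem 1.7.* Let $Z_\ell=\operatorname{range}(\Sigma^{-1/2}X_\ell)$. Then $Z_\ell=\operatorname{range}(\Gamma\Gamma^\top\Sigma Z_{\ell-1})$. By Lemma 5.1, the transition density is a constant times
$$\frac{|\det(Z'^\top\Sigma Z)|^{b-p}}{\det(Z^\top\Sigma^2Z)^{(b-p)/2}} .$$
The numerator is symmetric in $Z$ and $Z'$. So the chain is reversible with respect to $\det(Z^\top\Sigma^2Z)^{(b-p)/2}$. The two-step density is continuous and positive on a compact space, so Doeblin's theorem gives convergence. Changing variables back to $X$ with (F2) gives the stated law, because
$$\det(Z^\top\Sigma^2Z)=\det(X^\top\Sigma X)/\det(X^\top\Sigma^{-1}X).$$

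For the last claim, let $f(Z)$ be $\det(Z^\top\Sigma^2Z)$ divided by its maximum. Use the coordinates $T$ above, centered at the top eigenspace of $\Sigma$. If $\|T\|^2\le\eta$, then $f\ge\det(I+T^\top T)^{-1}\ge e^{-\eta p}$.

Under the uniform law, the density of $T$ decreases along rays. Also $\|T\|\le Cd$ with probability $1/2$, by (F3) and (F4). So $\{\|T\|^2\le\eta\}$ has uniform measure at least $\frac12(\sqrt\eta/Cd)^{pd}$. Under the stationary law, it follows that
$$\Pr\{f\le e^{-2\eta p}\}\le2\,(Cd/\sqrt\eta)^{pd}\,e^{-\eta p(b-p)/2}\le e^{-pd}.$$
Finally, $(X^\top\Sigma X)^{-1}\preceq X^\top\Sigma^{-1}X$. This gives $\det(X^\top\Sigma X)^2\ge\det(Z^\top\Sigma^2Z)$, and the two sides have the same maximum. ∎

## 6 Alternating least squares

*Proof of Theorem 1.8.* Put $\nu=m-dp+1$. Given $X$, we can write $y_i=\langle\Gamma_iX,AX\rangle+e_i$. The $e_i\sim N(0,s(X))$ are independent of the standard Gaussian features $\Gamma_iX$. The least squares error is thus multivariate Student:
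$$Y=AX+\sqrt{s(X)}\;G/\chi .$$
Here $G$ is standard Gaussian and $\chi^2$ is an independent $\chi^2_\nu$ variable. By (1), the density of $Y$ is a constant times
$$s(X)^{\nu/2}\big(s(X)+\|Y-AX\|_F^2\big)^{-\frac{m+1}2}=s(X)^{\nu/2}\big(\tau^2+\|YX^\top-A\|_F^2\big)^{-\frac{m+1}2}.$$
Lemma 2.1 now gives reversibility with respect to $s^{-\nu/2}$.

Assume from now on that $\tau=0$ and $A$ has rank $p$. Let $n=p(d-p)$ be the dimension of the space of subspaces. The function $s$ is comparable to the squared distance from $U$.

If $m\le p(2d-p)-2$, then $\nu<n$ and $s^{-\nu/2}$ is integrable. The resulting stationary law has no atom at $U$, so the stationary chain converges to $U$ with probability zero. From any other start, $X_1$ has a density with respect to this law. This proves part 2.

If $m\ge p(2d-p)$, then $\nu>n$. Let $X'=\operatorname{range}(Y)$, and let the basis $X$ tend to an eigenbasis $U$ of the range of $A$. Then $U^\top Y\to U^\top AU$, which is invertible, while $U_\perp^\top Y=\sqrt{s(X)}\,U_\perp^\top G/\chi$. Hence, pointwise in $(G,\chi)$,
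$$s(X')/s(X)\to\|U_\perp^\top G\|_F^2/\chi^2\sim\chi_n^2/\chi_\nu^2 .$$
Moreover $s(X')\le\|A-YX^\top\|_F^2=s(X)(1+\|G\|_F^2/\chi^2)$. So for $0<\theta<\nu/2$, dominated convergence gives
$$\mathbb E\left(\frac{s(X')}{s(X)}\right)^{\theta}\to\frac{\Gamma(n/2+\theta)\,\Gamma(\nu/2-\theta)}{\Gamma(n/2)\,\Gamma(\nu/2)} .$$
The limit is strictly log-convex in $\theta$, and it equals 1 at $\theta=0$ and at $\theta=(\nu-n)/2$. Take $\theta=(\nu-n)/4$. Then there are $q<1$ and $s_0>0$ such that $\mathbb E\,s(X')^\theta\le q\,s(X)^\theta$ whenever $s(X)^\theta\le s_0$.

By the supermartingale maximal inequality, a chain started in $\{s^\theta\le s_0/2\}$ never leaves $\{s^\theta\le s_0\}$ with probability at least $1/2$. On that event it almost surely converges to $U$. From any state outside $\{s^\theta\le s_0/2\}$, the density of $Y$ is uniformly bounded below on bounded sets. So the chain enters this set in one step with probability bounded away from zero.

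The probability of convergence is therefore bounded below uniformly over all starts. By Lévy's zero–one law it equals 1. ∎

## Appendix: Standard facts

**(F1) Blaschke–Petkantschin formula** [SW08]. For $p\le d$ and $f\ge0$,
$$\int_{\mathbb R^{d\times p}}f(Y)\,dY=c_{d,p}\int\!\!\int_{\mathbb R^{p\times p}}f(XR)\,|\det R|^{d-p}\,dR\,dX,$$
where $dX$ is the uniform law on $p$-dimensional subspaces.

**(F2) Uniform subspaces** [Eat89, Chi03]. The bottom $(d-p)\times p$ block $S$ of a uniformly random orthonormal $d\times p$ matrix has density proportional to $\det(I-S^\top S)^{-1/2}$ on $\{\|S\|<1\}$. The orthogonal polar factor of the top block is uniform and independent of $S$, so making the top block positive definite preserves this law. For invertible $M$, the map $X\mapsto\operatorname{range}(MX)$ has Jacobian proportional to $\det(X^\top M^\top MX)^{-d/2}$.

**(F3) Gaussian norm.** A standard Gaussian matrix $G$ with at most $d$ rows and columns satisfies $\mathbb E\|G\|\le2\sqrt d$ and $\Pr\{\|G\|>2\sqrt d+\sqrt{2u}\}\le e^{-u}$.

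**(F4) Smoothed inverse** [SST06]. For fixed $M\in\mathbb R^{j\times j}$ and standard Gaussian $G$, we have $\Pr\{\|(M+G)^{-1}\|\ge x\}\le2.35\sqrt j/x$.

**(F5) Gaussian composition** [BS16]. Suppose $L$ adaptive queries of $\ell_2$-sensitivity $\sqrt r$ are answered with Gaussian noise of variance $\sigma^2\ge8rL\varepsilon^{-2}\log(1/\delta)$. For $\varepsilon\le1$ and $\delta\le1/2$, the answers are $(\varepsilon,\delta)$-differentially private.

## References

- [AL17] Z. Allen-Zhu, Y. Li. First efficient convergence for streaming k-PCA. FOCS 2017.
- [AT22] J. Altschuler, K. Talwar. Privacy of noisy stochastic gradient descent: more iterations without more privacy loss. arXiv:2205.13710.
- [BDQ25] S. Bednarski, J. DeWitt, A. Quas. Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise. arXiv:2507.04058.
- [BDWY16] M.-F. Balcan, S. Du, Y. Wang, A. Yu. An improved gap-dependency analysis of the noisy power method. COLT 2016.
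- [BS16] M. Bun, T. Steinke. Concentrated differential privacy: simplifications, extensions, and lower bounds. TCC 2016.
- [Chi03] Y. Chikuse. *Statistics on Special Manifolds.* Springer, 2003.
- [CLP22] K. Chandrasekher, M. Lou, A. Pananjady. Alternating minimization for generalized rank one matrix sensing: sharp predictions from a random initialization. Preprint, 2022.
- [CSS13] K. Chaudhuri, A. Sarwate, K. Sinha. Near-optimal algorithms for differentially-private principal components. arXiv:1207.2812.
- [DS26] J. Düngler, A. Sanyal. Optimal rates for adaptive private k-PCA. arXiv:2611.12419.
- [DTTZ14] C. Dwork, K. Talwar, A. Thakurta, L. Zhang. Analyze Gauss. STOC 2014.
- [Eat89] M. Eaton. *Group Invariance Applications in Statistics.* IMS, 1989.
- [EN26] A. Ene, H. Nguyen. Gap-free differentially private PCA for Gaussian data. arXiv:2609.31614.
- [For13] P. Forrester. Lyapunov exponents for products of complex Gaussian random matrices. arXiv:1206.2001.
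- [Fur63] H. Furstenberg. Noncommuting random products. Trans. AMS, 1963.
- [GKTY26] A. Gu, S. Kumar, K. Tian, C. Yang. Gap-free streaming PCA beyond rank-one updates. arXiv:2609.26508.
- [GLLR21] R. Ge, H. Lee, J. Lu, A. Risteski. Efficient sampling from the Bingham distribution. ALT 2021.
- [HP14] M. Hardt, E. Price. The noisy power method: a meta algorithm with applications. arXiv:1311.2495.
- [HR13] M. Hardt, A. Roth. Beyond worst-case analysis in private singular vector computation. STOC 2013.
- [JNS13] P. Jain, P. Netrapalli, S. Sanghavi. Low-rank matrix completion using alternating minimization. STOC 2013.
- [KT13] M. Kapralov, K. Talwar. On differentially private low rank approximation. SODA 2013.
- [LMV21] J. Leake, C. McSwiggen, N. Vishnoi. Sampling matrices from Harish-Chandra–Itzykson–Zuber densities. STOC 2021.
- [LWMW25] Y. Lin, E. Wang, Y.-A. Ma, Y.-X. Wang. Purifying approximate differential privacy with randomized post-processing. arXiv:2503.21071.
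- [MCJ13] I. Mitliagkas, C. Caramanis, P. Jain. Memory limited, streaming PCA. NIPS 2013.
- [MTW08] J. Marklof, Y. Tourigny, L. Wolowski. Explicit invariant measures for products of random matrices. arXiv:math-ph/0507069.
- [New86] C. Newman. The distribution of Lyapunov exponents: exact results for random matrices. Comm. Math. Phys., 1986.
- [SST06] A. Sankar, D. Spielman, S.-H. Teng. Smoothed analysis of the condition numbers and growth factors of matrices. SIAM J. Matrix Anal. Appl., 2006.
- [SW08] R. Schneider, W. Weil. *Stochastic and Integral Geometry.* Springer, 2008.
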